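\documentclass{amsart}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\rd{\text{\rm d}}
\def\re{\text{\rm e}}
\def\ri{\text{\rm i}}

\begin{document}

\title{Spin correlations of aperiodic Ising chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the ground state of the quantum Ising chain
$$
H=-\sum_i J_i\,\sigma_i\sigma_{i+1}-\sum_i h_i\,X_i\,,
$$
where the couplings are modulated. Luck (1993) predicted that a modulation
generated by a substitution leaves the chain in Onsager's universality class
precisely when the sums of the $\ln(J_i/h_i)$ are bounded at the critical
point. We express the spin correlations through a pair of Stieltjes continued
fractions, and show that the logarithm of the magnetisation is a Lipschitz
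functional of this pair. For every primitive substitution with bounded sums,
and for a modulation of any strength, we deduce that the spontaneous
magnetisation and the two-point function are asymptotic to those of the
homogeneous chain, up to one local factor for each spin. In particular, their
exponents are $1/8$ and $1/4$. When the sums are unbounded, the dynamical
exponent exceeds one. The method also covers quasi-periodic chains, a class of
random chains, and the magnetisation of a layered planar Ising model.
\end{abstract}

\maketitle

\section{Introduction}
Let $\mathbf s=(s_k)_{k\in\mathbb Z}$ be a sequence of positive numbers, let
$0\le\delta\le1$, and set
\begin{equation}
J_i:=\frac{1}{\sqrt{s_{2i+1}s_{2i+2}}}\,,\qquad
h_i:=\frac{\re^{-\delta}}{\sqrt{s_{2i}s_{2i+1}}}\,.
\label{couplings}
\end{equation}
Any positive couplings can be written in this way. On an interval of integers
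$\Lambda=(p,q)$, the {\em quantum Ising chain} is defined by
\begin{equation}
H:=-\sum_{p\le i<q}J_i\,\sigma_i\sigma_{i+1}-\sum_{p<i<q}h_i\,X_i\,,
\qquad \sigma_p=\sigma_q=1\,,
\label{hamiltonian}
\end{equation}
where $\sigma_i=\pm1$ is the spin at the site $i$ and $X_i$ is the operator
that flips it. The ground state is unique, and we write
$$
m_x^\Lambda:=\langle\sigma_x\rangle\,,\qquad
g_{xy}^\Lambda:=\langle\sigma_x\sigma_y\rangle
$$
for the {\em magnetisation} and the {\em two-point function}. Both decrease
as $\Lambda$ grows, so they are also defined for infinite intervals. We omit
the superscript when $\Lambda=\mathbb Z$.

A bar will always refer to the {\em homogeneous} chain $s_k\equiv1$, with the
same $\delta$ and $\Lambda$. Its critical point is $\delta=0$, and Pfeuty
(1970) showed that
\begin{equation}
\bar m=\left(1-\re^{-2\delta}\right)^{1/8}\quad\text{and, for $\delta=0$,}\quad
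\bar g_{xy}\sim c_0\,|x-y|^{-1/4}\;\;\text{as $|x-y|\to\infty$}\,,
\label{pfeuty}
\end{equation}
with $c_0>0$. These are the exponents of Onsager's planar model.

Now let the couplings be modulated, for instance according to the Fibonacci
word. Two questions arise:
\begin{enumerate}
\item Which modulations leave the chain in Onsager's class?
\item When a modulation does so, how much of (\ref{pfeuty}) survives?
\end{enumerate}

Extending the argument of Harris (1974) for random media, Luck (1993)
predicted the answer to the first question for couplings generated by a
substitution. It depends on the {\em fluctuation} $V$, defined at the critical
point by
\begin{equation}
V_0:=0\,,\qquad V_{i+1}-V_i:=\ln(J_i/h_i)\,.
\label{fluctuation}
\end{equation}
The modulation should be irrelevant if $V$ is bounded, however strong it may
be, and should change the critical behaviour otherwise. This is the
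{\em Harris--Luck criterion}. It has been confirmed for quantities that can be
read from the spectrum of a tridiagonal matrix. The bulk spin correlations,
however, are large determinants with no Toeplitz structure. To our knowledge,
their predicted behaviour has remained unproved even for the Fibonacci chain.
We prove it here.

Our starting point is the approach of Marklof, Tourigny \& Wo{\l}owski (2007)
to the Pad\'e approximation of random series. They treat a Stieltjes continued
fraction as the response of an inhomogeneous Krein string, and they control
what is transmitted along the string by a product of the tails of the
fraction. We shall see that the same two objects determine the spin
correlations. We first describe this reduction, and then state the results.

\subsection{Free fermions}
For finite $\Lambda$, let $B$ be the bidiagonal matrix, indexed by
$p\le i,j<q$, with
$$
B_{ii}=J_i\,,\qquad B_{i,i-1}=-h_i\,,
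$$
and let $U:=B(B^\top B)^{-1/2}$ be its orthogonal polar factor. We denote by
$U_{PQ}$ the block with rows in $P$ and columns in $Q$, and abbreviate
$U_{PP}$ to $U_P$. The following goes back to Lieb, Schultz \& Mattis (1961);
the derivation is recalled in Appendix \ref{fermionAppendix}.

\begin{lemma}
For $p<x<y<q$,
$$
m^\Lambda_x=\det U_{[p,x)}=\det U_{[x,q)}\,,\qquad
g^\Lambda_{xy}=\det U_{[p,x)\cup[y,q)}\,.
$$
\label{fermionLemma}
\end{lemma}

The energies of the fermions are twice the singular values of $B$. We write
$\varepsilon_\Lambda$ for the least singular value, and note that
\begin{equation}
(B^{-1})_{ij}=\re^{-\delta(i-j)}\sqrt{s_{2i+2}\,s_{2j+1}}\quad
\text{for $j\le i$}\,,
\label{inverseOfB}
\end{equation}
the other entries being zero.

\subsection{Correlation inequalities}
By the Trotter formula, expectations of products of spins are limits of
expectations in a classical ferromagnet (see Bj\"ornberg \& Grimmett 2009).
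Shrinking $\Lambda$ amounts to applying an infinite longitudinal field at two
sites. Hence the inequalities of Griffiths (1967) and of Griffiths, Hurst \&
Sherman (1970) give the following:
\begin{enumerate}
\item[(G)] $m_x^\Lambda$ and $g_{xy}^\Lambda$ increase with $\delta$ and
decrease with $\Lambda$, and $g^\Lambda_{xy}\ge m^\Lambda_xm^\Lambda_y\ge0$.
\item[(GHS)] $g^\Lambda_{xy}-m^\Lambda_xm^\Lambda_y$ increases with $\Lambda$.
\end{enumerate}

\subsection{Two Krein strings}
Fix a site $x$ in a finite interval $\Lambda$, and put $N_+:=q-x$,
$N_-:=x-p$. Read the sequence $\mathbf s$ outwards from $x$ by setting
$s_k^+:=s_{2x+k}$ and $s_k^-:=s_{2x+1-k}$ for $k\ge1$, and let
$$
a^\pm_{2j-1}:=s^\pm_{2j-1}\,\re^{(2j-1)\delta}\,,\qquad
a^\pm_{2j}:=s^\pm_{2j}\,\re^{-(2j-1)\delta}\,,\qquad 1\le j\le N_\pm\,.
$$
Then $h_x=(a_1^+a_1^-)^{-1/2}$, and the couplings that follow on either side
are the numbers $(a_k^\pm a_{k+1}^\pm)^{-1/2}$. The $a_k^\pm$ are the
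alternating masses and lengths of two Krein strings, which have the Stieltjes
functions
\begin{equation}
Z_\pm(\eta):=\cfrac{1}{\eta a_1^\pm+\cfrac{1}{\eta a_2^\pm+\cdots+
\cfrac{1}{\eta a^\pm_{2N_\pm}}}}\,,\qquad\eta>0\,.
\label{continuedFraction}
\end{equation}
This is the continued fraction of Marklof {\em et al.} (2007), with
$t=\eta^{-2}$. Let $u_k^\pm$ be the product of its first $k$ tails, so that
$u^\pm_1=Z_\pm$. Equivalently, dropping the sign, $u$ is the positive solution of
\begin{equation}
u_{k-1}-u_{k+1}=\eta a_ku_k\quad(1\le k\le2N)\,,\qquad u_0=1\,,\;\;u_{2N+1}=0\,.
\label{recurrence}
\end{equation}

The magnetisation depends only on the pair $(Z_-,Z_+)$. The main tool of the
paper is the following estimate of this dependence. It requires no hypothesis
on the couplings, and involves no constant that depends on the size of the
system.

\begin{proposition}
Let $m$ and $m'$ be the magnetisations at sites of two finite chains, and let
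$(Z_-,Z_+)$ and $(Z_-',Z_+')$ be the corresponding Stieltjes functions. Then
$$
\left|\ln\frac{m}{m'}\right|\le\int_0^\infty
\Big(Z_-\,|Z_+-Z_+'|+Z_+'\,|Z_--Z_-'|\Big)\,\frac{\rd\eta}{\eta}\,.
$$
\label{stabilityProposition}
\end{proposition}

For small $\eta$, a string with a well-defined mean density responds like a
homogeneous one. The proposition converts this fact about a linear recurrence
into a fact about the spins.

\subsection{Statement of the main results}
Fix $D\ge1$ and $0<\kappa<1$. We say that the site $x$ is {\em regular} if,
for both signs and every $n\ge1$,
\begin{equation}
\Big|\sum_{j=1}^n(s^\pm_{2j-1}-1)\Big|\le Dn^{1-\kappa}\,,\quad
\Big|\sum_{j=1}^n(s^\pm_{2j}-1)\Big|\le Dn^{1-\kappa}\,,\quad
s_n^\pm\ge\re^{-Dn}\,.
\label{regular}
\end{equation}
The value $1$ of the two means is only a normalisation. Multiplying the odd
$s_k$ by one constant and the even $s_k$ by another multiplies $H$ by a
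constant, and does not change the ground state.

\begin{theorem}
There are a constant $C=C(D,\kappa)$ and, for each regular site $x$, an
amplitude $A_x\in[1/C,C]$ that depends only on $\mathbf s$ and $x$, with the
following properties:
\begin{enumerate}
\item For every $\delta\in[0,1]$ and every interval $\Lambda$ containing $x$,
$$
C^{-1}\,\bar m_x^\Lambda\le m_x^\Lambda\le C\,\bar m_x^\Lambda\,.
$$
\item As $\delta\to0+$,
$$
m_x\sim A_x\,(2\delta)^{1/8}\,.
$$
\item If $x$ and $y$ are regular then, as $\delta\to0$ and $|x-y|\to\infty$ in
any manner,
$$
g_{xy}\sim A_xA_y\,\bar g_{xy}\,.
$$
In particular, $g_{xy}\sim c_0\,A_xA_y\,|x-y|^{-1/4}$ at $\delta=0$.
\end{enumerate}
The limits are uniform with respect to $\mathbf s$ and to the regular sites.
\label{mainTheorem}
\end{theorem}

Thus the exponents, the amplitude ratio and the whole scaling function of the
ordered phase are those of the homogeneous chain.

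Next, let $\zeta$ be a {\em primitive substitution} on a finite alphabet: some
power of $\zeta$ maps every letter to a word that contains all the letters. A
finite word is {\em admissible} if it is a factor of some $\zeta^n(a)$. Let
$\omega=(\omega_i)_{i\in\mathbb Z}$ be a word whose finite factors are all
admissible. Each letter $a$ has a frequency $f_a>0$ in $\omega$. Given positive
functions $J$ and $h$ on the alphabet, we set
\begin{equation}
J_i=J(\omega_i)\,,\quad h_i=\re^{-\delta}h(\omega_i)\,,\quad\text{where}\quad
\sum_af_a\ln\frac{J(a)}{h(a)}=0\,.
\label{substitutionCouplings}
\end{equation}
The last condition places the critical point at $\delta=0$.

\begin{theorem}
Let the couplings be given by (\ref{substitutionCouplings}). Define $V$ and
$\varepsilon_\Lambda$ at $\delta=0$.
\begin{enumerate}
\item If $V$ is bounded then, after normalisation, all the sites are regular
with the same $D$ and $\kappa$, and so theorem \ref{mainTheorem} holds at every
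site. Moreover, $\varepsilon_\Lambda\asymp|\Lambda|^{-1}$.
\item If $V$ is unbounded, then there are $z>1$ and $C$ such that
$\varepsilon_\Lambda\le C\,|\Lambda|^{-z}$ for every finite interval $\Lambda$.
\end{enumerate}
\label{luckTheorem}
\end{theorem}

Since the dynamical exponent of Onsager's class is $z=1$, this establishes the
Harris--Luck criterion for every primitive substitution. We do not determine
the spin exponents in the second case. Nor do we treat the disordered phase
$\delta<0$, or the correlations of more than two spins.

\subsection{Relation to other work}
Tracy (1988) analysed the specific heat of a layered Fibonacci model. The
surface magnetisation is given by a simple sum, and was studied for several
substitutions by Turban, Igl\'oi \& Berche (1994). Hermisson, Grimm \& Baake
(1997) found the scaling of the fermion spectrum by an exact renormalisation.
The assertions about $\varepsilon_\Lambda$ in theorem \ref{luckTheorem} are
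therefore known in substance. We prove them so that the criterion is complete.

Bulk spin exponents are known for aperiodic models that are $Z$-invariant
(Baake, Grimm \& Baxter 1994; Chelkak, Izyurov \& Mahfouf 2023), but this
property ties the couplings to the geometry. There are also perturbative
results. Gallone \& Mastropietro (2024) proved Harris--Luck irrelevance for the
energy correlations of the planar model under a weak, smooth, quasi-periodic
modulation in both directions. A recent preprint (OpenAI 2026) treats spin
correlations under weak square-symmetric multispin interactions. Chelkak (2024)
proved the convergence of critical interfaces on a large class of irregular
graphs. For some layered models, that theory may yield the critical one-arm
exponent up to a term $o(1)$, but it does not supply the asymptotics of the
spin correlations.

Three of our ingredients have close precedents. Chelkak, Hongler \& Mahfouf
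(2019) wrote the magnetisation of a general layered model as a minor of the
square root of a Jacobi matrix, and asked for its asymptotic analysis; lemma
\ref{determinantLemma} is a variant of their formula. Lemma \ref{ratioLemma}
is an inhomogeneous counterpart of the expansion of Wu, McCoy, Tracy \&
Barouch (1976). The first bound in lemma \ref{stringLemma} is a form of Kac's
inequality for strings (see Kac \& Krein 1974). {\em What is new here is
proposition \ref{stabilityProposition}, and the resulting asymptotics of the
bulk spin correlations, which need neither a small parameter nor
$Z$-invariance.}

The paper is organised as follows. Proposition \ref{stabilityProposition} is
proved in \S\ref{magnetisationSection}. In \S\ref{stringSection}, we compare
the strings with homogeneous ones and obtain the first two statements of
theorem \ref{mainTheorem}. The third is proved in \S\ref{twoPointSection}, and
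theorem \ref{luckTheorem} in \S\ref{substitutionSection}. We end with some
illustrations in \S\ref{illustrationSection}.

\section{The formula for the magnetisation}
\label{magnetisationSection}
In this section $\Lambda$ is finite. Give row $i$ of $B$ the label $2i+1$, and
column $j$ the label $2j+2$. Let $\mathscr S$ be the antisymmetric matrix with
$\mathscr S_{2i+1,2j+2}=B_{ij}$ whose entries vanish between labels of equal
parity. It is tridiagonal, with superdiagonal $J_p,h_{p+1},J_{p+1},\ldots$. If
we list the odd labels first, then
\begin{equation}
G:=(\eta+\mathscr S)^{-1}=
\begin{pmatrix}
\eta\,(BB^\top+\eta^2)^{-1}&-B\,(B^\top B+\eta^2)^{-1}\\
(B^\top B+\eta^2)^{-1}B^\top&\eta\,(B^\top B+\eta^2)^{-1}
\end{pmatrix}.
\label{greenFunction}
\end{equation}
Consequently,
\begin{equation}
U_{ij}=-\frac2\pi\int_0^\infty G_{2i+1,2j+2}\,\rd\eta
=\frac2\pi\int_0^\infty G_{2j+2,2i+1}\,\rd\eta\,.
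\label{polarIntegral}
\end{equation}

Cut the chain between the labels $2x$ and $2x+1$. Denote by $G^-$ and $G^+$ the
inverses of the two diagonal blocks of $\eta+\mathscr S$, and set
$$
\phi_-:=e_{2x}/\sqrt{a_1^-}\,,\qquad\phi_+:=e_{2x+1}/\sqrt{a_1^+}\,,\qquad
w:=Z_-Z_+\,.
$$
The two halves are coupled by $\phi_-\phi_+^\top-\phi_+\phi_-^\top$. The
recurrence (\ref{recurrence}) says that $G^+\phi_+$ has the entry
$\sqrt{a_k^+}\,u_k^+$ at the label $2x+k$. From this and its mirror image,
$\phi_\pm^\top G^\pm\phi_\pm=Z_\pm$. By Schur's formula, the diagonal blocks of
$G$ are therefore
\begin{equation}
\left((G^\pm)^{-1}+Z_\mp\,\phi_\pm\phi_\pm^\top\right)^{-1}.
\label{schur}
\end{equation}
In particular,
\begin{equation}
G_{2x+k,2x+1}=\sqrt{a_1^+a_k^+}\;\frac{u_k^+}{1+w}\,,\qquad k\ge1\,.
\label{greenColumn}
\end{equation}

Put $P:=[p,x)$, and regard $\phi:=\phi_-$ as a vector indexed by $P$. Let
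$$
\mathscr J:=B_P^\top B_P\,,\qquad R_\eta:=(\mathscr J+\eta^2)^{-1},\qquad
\tilde R_\eta:=\left(\mathscr J+\eta^2+\eta Z_+\phi\phi^\top\right)^{-1}.
$$
If $\mu$ is the spectral measure of $\mathscr J^{1/2}$ in the vector $\phi$, then
\begin{equation}
Z_-(\eta)=\eta\,\phi^\top R_\eta\phi
=\int_0^\infty\frac{\eta\,\mu(\rd\lambda)}{\lambda^2+\eta^2}\,,
\qquad\tilde R_\eta\phi=\frac{R_\eta\phi}{1+w}\,.
\label{stieltjesIntegral}
\end{equation}

\begin{lemma}
Let
$$
M:=\frac2\pi\int_0^\infty\tilde R_\eta\,\rd\eta\,.
$$
Then $U_P=B_PM$, and so $m_x^\Lambda=\det B_P\,\det M$.
\label{determinantLemma}
\end{lemma}

\begin{proof}
By (\ref{schur}), the left block of $G$ is the inverse of
$$
\begin{pmatrix}\eta&B_P\\-B_P^\top&\eta+Z_+\phi\phi^\top\end{pmatrix}.
$$
The upper right corner of this inverse is $-B_P\tilde R_\eta$. Now apply
(\ref{polarIntegral}) and lemma \ref{fermionLemma}.
\end{proof}

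The matrix $M$ is positive definite, and the right half of the chain enters it
only through $Z_+$. We define the {\em kernel} of the ordered pair $(Z_-,Z_+)$ by
\begin{equation}
F(\eta,\nu):=\phi^\top R_\eta\,M^{-1}R_\nu\,\phi\,.
\label{kernel}
\end{equation}
We use the same definitions when $Z_+$ is a convex combination of continued
fractions of the form (\ref{continuedFraction}). Reflecting the chain exchanges
the roles of $Z_-$ and $Z_+$.

\begin{proof}[Proof of proposition \ref{stabilityProposition}]
Let $m''$ be the magnetisation of the chain formed from the left string of the
first chain and the right string of the second. For $0\le\tau\le1$, replace
$Z_+$ by $\tau Z_++(1-\tau)Z_+'$, and attach the subscript $\tau$ to the
resulting quantities. Differentiating $\ln\det M_\tau$ and using
(\ref{stieltjesIntegral}), we obtain
\begin{equation}
\ln\frac m{m''}=-\frac2\pi\int_0^1\!\!\int_0^\infty
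\frac{\eta\,(Z_+-Z_+')}{(1+w_\tau)^2}\,F_\tau(\eta,\eta)\,\rd\eta\,\rd\tau\,.
\label{variation}
\end{equation}
By the integral representation of a Stieltjes function, $\eta Z_+(\eta)$
increases with $\eta$, and this property passes to convex combinations. Hence
$\tilde R_\nu\ge\tilde R_\eta$ for $\nu\le\eta$, which gives
$$
M\ge\frac{2\eta}\pi\,\tilde R_\eta\quad\text{for every $\eta>0$}\,.
$$
It follows that
\begin{equation}
F(\eta,\eta)=(1+w)^2\,\phi^\top\tilde R_\eta M^{-1}\tilde R_\eta\phi
\le(1+w)^2\,\frac\pi{2\eta}\,\phi^\top\tilde R_\eta\phi
=\frac\pi2\,\frac{(1+w)Z_-}{\eta^2}\,.
\label{diagonalBound}
\end{equation}
Thus $|\ln(m/m'')|\le\int_0^\infty Z_-|Z_+-Z_+'|\,\rd\eta/\eta$. The same
argument, applied to the reflected chains, bounds $|\ln(m''/m')|$.
\end{proof}

To obtain limits as well as bounds, we need the continuity of the kernel.

\begin{lemma}
Let $C_0$ be a constant, and consider pairs such that $Z_\pm\le C_0$ on
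$(0,\infty)$. Below, $C$ depends only on $C_0$.
\begin{enumerate}
\item If $\mathscr J\ge\lambda_0^2$, then
$F(\eta,\eta)\le C/(\eta^2+\lambda_0^2)$.
\item If a sequence of such pairs converges pointwise, then so do the kernels.
Their limit depends only on the limit of the pairs.
\end{enumerate}
\label{continuityLemma}
\end{lemma}

\begin{proof}
By (\ref{stieltjesIntegral}), $\mu([0,\lambda])\le2\lambda Z_-(\lambda)\le2C_0\lambda$.
Hence, for every non-negative decreasing function $\chi$,
\begin{equation}
\int_0^\infty\chi\,\rd\mu\le2C_0\int_0^\infty\chi(\lambda)\,\rd\lambda\,.
\label{measureBound}
\end{equation}
Set $v_\eta:=\mathscr J^{1/4}R_\eta\phi$ and
$$
F_0(\eta,\nu):=v_\eta^\top v_\nu=\int_0^\infty
\frac{\lambda\,\mu(\rd\lambda)}{(\lambda^2+\eta^2)(\lambda^2+\nu^2)}\,.
$$
The formula for the inverse of a rank-one perturbation gives
$$
\mathscr J^{1/4}M\mathscr J^{1/4}=I-\mathscr V\,,\qquad
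\mathscr V:=\frac2\pi\int_0^\infty\frac{\eta Z_+}{1+w}\,v_\eta v_\eta^\top\,\rd\eta\,.
$$
Since $\eta Z_+\phi\phi^\top\le w\,(\mathscr J+\eta^2)$, we have
$\tilde R_\eta\ge R_\eta/(1+C_0^2)$. Therefore
$0\le\mathscr V\le C_0^2/(1+C_0^2)$, and
\begin{equation}
F(\eta,\nu)=\sum_{n=0}^\infty v_\eta^\top\mathscr V^nv_\nu\,.
\label{neumann}
\end{equation}
In particular, $F(\eta,\eta)\le(1+C_0^2)F_0(\eta,\eta)$. On the support of
$\mu$, the integrand of $F_0(\eta,\eta)$ is at most
$C(\lambda^2+\eta^2+\lambda_0^2)^{-3/2}$. So the first statement follows from
(\ref{measureBound}).

Now take a convergent sequence of pairs. By (\ref{measureBound}), the measures
$\mu$ are vaguely precompact, and continuous functions that are
$O(\lambda^{-2})$ at infinity are uniformly integrable. Every limit point thus
has the limit of $Z_-$ as its transform (\ref{stieltjesIntegral}). It follows
that $\mu$ converges vaguely and that $F_0$ converges pointwise. Next, use
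$\lambda/(\lambda^2+\eta^2)\le(\lambda\eta)^{-1/2}$ in (\ref{measureBound}). By
symmetry, this yields
$$
F_0(\eta,\nu)\le\frac C{\eta\nu}\,\re^{-\frac12|\ln(\eta/\nu)|}\,.
$$
The $n$th term of (\ref{neumann}) is an $n$-fold integral of a product of
$n+1$ factors $F_0$ and $n$ weights $\frac2\pi\eta_iZ_+/(1+w)\le C\eta_i$. In
the variables $\ln\eta_i$, it is dominated by a convolution of integrable
functions. So each term converges. The series converges uniformly because of
the bound on $\mathscr V$.
\end{proof}

\section{Comparison with the homogeneous string}
\label{stringSection}
In this section and the next, $x$ is a regular site, and constants depend only
on $D$ and $\kappa$ unless we say otherwise. We consider one of the two strings
and drop the sign. By (\ref{recurrence}), the $u_k$ decrease along the even
indices and along the odd indices. Moreover, for $0\le n<n'\le N$,
\begin{equation}
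u_{2n}-u_{2n'}=\eta\sum_{j=n+1}^{n'}a_{2j-1}u_{2j-1}\,,\qquad
u_{2n+1}-u_{2n'+1}=\eta\sum_{j=n+1}^{n'}a_{2j}u_{2j}\,.
\label{summed}
\end{equation}

\begin{lemma}
For all $\delta\in[0,1]$, $N\ge1$ and $\eta>0$,
$$
Z\le C\min\left\{1,\,\frac1\eta,\,\frac\eta\delta\right\}
\quad\text{and}\quad|Z-\bar Z|\le C\eta^\kappa\,.
$$
\label{stringLemma}
\end{lemma}

\begin{proof}
By (\ref{regular}), $\sum_{j\le n}a_{2j-1}\ge n/C$ and
$\sum_{j\le n}a_{2j}\le C\min\{n,1/\delta\}$. So (\ref{summed}) gives, for
$1\le n\le N$,
\begin{equation}
u_{2n-1}\le\frac C{\eta n}\,,\qquad
Z\le u_{2n+1}+C\eta\min\{n,1/\delta\}\,.
\label{kac}
\end{equation}
The choices $n=1$, $n=N$ and, for $\eta\le1$, $n=\min\{N,\lceil1/\eta\rceil\}$
yield the first bound. In particular, $u_k\le C$ for all $k$.

For the second bound we may assume that $\eta\le1$. Let $(e_j)$ be either
$(s_{2j-1}-1)$ or $(s_{2j}-1)$. Let $(\chi_j)$ be a non-negative decreasing
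sequence of finite support with $\chi_1\le C$ and $\eta\sum\chi_j\le C$.
Summing by parts twice, and then splitting the sum at $j=1/\eta$, we find
\begin{equation}
\eta\,\Big|\sum_je_j\chi_j\Big|\le D\eta\sum_jj^{1-\kappa}(\chi_j-\chi_{j+1})
\le D\eta\sum_jj^{-\kappa}\chi_j\le C\eta^\kappa\,.
\label{abel}
\end{equation}

Both $(\bar a_{2j}\bar u_{2j})$ and $(\bar a_{2j-1}\bar u_{2j-1})$ qualify as
$(\chi_j)$. Indeed, the bounds on their sums follow from (\ref{summed}). The
first sequence decreases at each step by at least the factor $\re^{-2\delta}$.
Since $\bar u_{2j-1}=\eta\sum_{i\ge j}\bar a_{2i}\bar u_{2i}$, the sequence
$(\bar u_{2j-1})$ does too, and hence the second sequence is decreasing. The
two sequences still qualify after multiplication by $u_{2j}$ and $u_{2j-1}$
respectively.

Finally, the Wronskian $W_k:=u_{k+1}\bar u_k-u_k\bar u_{k+1}$ satisfies
\begin{equation}
W_{k-1}+W_k=-\eta\,(a_k-\bar a_k)\,u_k\bar u_k\,,
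\label{wronskian}
\end{equation}
with $W_0=Z-\bar Z$ and $W_{2N}=0$. As $a_k=s_k\bar a_k$, we obtain
$$
Z-\bar Z=\eta\sum_{k=1}^{2N}(-1)^k(s_k-1)\,\bar a_k\bar u_ku_k\,.
$$
Apply (\ref{abel}) to the even terms and to the odd terms.
\end{proof}

\begin{proposition}
The first statement of theorem \ref{mainTheorem} holds. Furthermore, there is a
number $A_x\in[1/C,C]$ such that
$$
m_x^\Lambda=\big(A_x+o(1)\big)\,\bar m_x^\Lambda\quad
\text{as $\delta\to0$ and $N_\pm\to\infty$}\,,
$$
uniformly over the sequences $\mathbf s$ for which $x$ is regular. The interval
$\Lambda$ may be infinite.
\label{amplitudeProposition}
\end{proposition}

\begin{proof}
It suffices to consider finite intervals, since the estimates are uniform.
Apply proposition \ref{stabilityProposition} with $Z_\pm'=\bar Z_\pm$. By lemma
\ref{stringLemma}, the integrand is at most
$C\min\{\eta^{\kappa-1},\eta^{-3}\}$. This proves the first statement.

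The sequences for which $x$ is regular form a compact subset of
$(0,\infty)^{\mathbb Z}$. Suppose that $\mathbf s^{(n)}\to\mathbf s$ in this
set, while $\delta\to0$ and $N_\pm\to\infty$. The infinite continued fractions
with coefficients $\eta s_k^\pm$ converge, because $\sum_ks_k^\pm=\infty$.
Also, a continued fraction with positive coefficients lies between any two of
its consecutive truncations. Hence $Z_\pm$ converges pointwise to a limit that
depends only on $\mathbf s$. The same is true of $\bar Z_\pm$.

Now $\ln(m_x^\Lambda/\bar m_x^\Lambda)$ is a sum of two integrals of the form
(\ref{variation}). Their integrands converge pointwise by lemma
\ref{continuityLemma}. By (\ref{diagonalBound}), they are dominated by
$C\min\{\eta^{\kappa-1},\eta^{-3}\}$. So the ratio has a limit $A_x(\mathbf s)$,
which does not depend on the approximating sequence. This implies that $A_x$
is continuous and, by compactness, that the convergence is uniform.
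\end{proof}

The second statement of theorem \ref{mainTheorem} follows from this proposition
and (\ref{pfeuty}). For the third, we shall also need to compare the products
of tails.

\begin{lemma}
If $r\le N$ is larger than a constant, then
$$
\re^{-\delta r}u_{2r}\le\frac C{1+\eta^2r^2}\,.
$$
If also $\eta\le1$, then
$|u_{2r}-\bar u_{2r}|\le C\eta^\kappa\exp\left(C\eta r\,\re^{2\delta r}\right)$.
\label{tailLemma}
\end{lemma}

\begin{proof}
Let $n=\lfloor r/4\rfloor$. By (\ref{summed}) and (\ref{regular}),
$$
1\ge\eta\,u_{4n+1}\sum_{j=n+1}^{2n}a_{2j-1}\ge\frac{\eta n}2\,\re^{2n\delta}u_{4n+1}\,,
\quad
u_{4n+1}\ge\eta\,u_{2r}\sum_{j=2n+1}^{3n}a_{2j}\ge\frac{\eta n}2\,\re^{-6n\delta}u_{2r}\,.
$$
Together with $u_{2r}\le1$, this gives the first bound.

Next, put $d_k:=u_k-\bar u_k$, so that $d_0=0$ and $|d_1|\le C\eta^\kappa$.
Subtract the equations (\ref{summed}) for the two strings, and write
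$a_lu_l-\bar a_l\bar u_l=(s_l-1)\bar a_l\bar u_l+a_ld_l$. By (\ref{abel}),
$$
|d_{k+1}|\le C\eta^\kappa+\eta\sum_{l\le k}a_l|d_l|\,.
$$
Since $\sum_{l\le2r}a_l\le Cr\,\re^{2\delta r}$, Gronwall's lemma completes the
proof.
\end{proof}

\section{The two-point function}
\label{twoPointSection}
Let $\Lambda$ be finite, $x<y$ and $r:=y-x$. Let $F$ be the kernel of the pair
$(Z_-,Z_+)$ at $x$, and $F'$ the kernel of the pair $(Z_+,Z_-)$ at $y$. Define
the {\em transmission} from $x$ to $y$ by
$$
T(\eta):=\frac2\pi\,\frac{\re^{-\delta r}\,u_{2r}^+(\eta)}{1+w(\eta)}\,,
$$
where $u^+$ and $w$ refer to the site $x$.

\begin{lemma}
The ratio $\mathscr R:=g_{xy}^\Lambda/(m_x^\Lambda m_y^\Lambda)$ is given by
$$
\mathscr R=1+\sum_{n=1}^\infty\frac1{(n!)^2}\int_{(0,\infty)^{2n}}
\det\left[F(\eta_i,\nu_j)\right]\det\left[F'(\eta_i,\nu_j)\right]
\prod_{i=1}^nT(\eta_i)\,\nu_i^2\,T(\nu_i)\,\rd\eta_i\,\rd\nu_i\,.
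$$
\label{ratioLemma}
\end{lemma}

\begin{proof}
Put $P=[p,x)$ and $Q=[y,q)$. Let $\phi'$ be the vector $\phi_+$ at $y$, let
$R'_\eta:=(B_QB_Q^\top+\eta^2)^{-1}$, and let $M'$ be the corresponding matrix
of the reflected chain. Lemma \ref{determinantLemma} and its mirror image give
$U_P=B_PM$ and $U_Q=M'B_Q$.

Let $G^-$ belong to the cut at $x$, and $G^+$ to the cut at $y$. Apply the
resolvent identity at both cuts. The block of $G$ with rows $k\le2x$ and
columns $l>2y$ is then seen to be
$$
h_xh_y\,G_{2x+1,2y}\;G^-e_{2x}\,e_{2y+1}^\top G^+
=-\frac\pi2\,T(\eta)\;G^-\phi\,\phi'^\top G^+\,.
$$
For the equality, we have used $G_{2x+1,2y}=-G_{2y,2x+1}$, equation
(\ref{greenColumn}), and the relations $h_y^{-2}=a_{2r}^+a_{2r+1}^+$ and
$a^+_{2r+1}=\re^{2\delta r}s_{2y+1}\re^{\delta}$.

By (\ref{greenFunction}), the odd and even parts of $G^-\phi$ are
$-B_PR_\eta\phi$ and $\eta R_\eta\phi$. Those of $\phi'^\top G^+$ are
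$\eta\,\phi'^\top R'_\eta$ and $-\phi'^\top R'_\eta B_Q$. So
(\ref{polarIntegral}) yields
$$
U_{PQ}=\int_0^\infty T(\eta)\,B_PR_\eta\phi\,\phi'^\top R_\eta'B_Q\,\rd\eta\,,
\qquad
U_{QP}=-\int_0^\infty\nu^2T(\nu)\,R_\nu'\phi'\,\phi^\top R_\nu\,\rd\nu\,.
$$
Hence, by lemma \ref{fermionLemma},
\begin{align*}
\mathscr R&=\det\left(I-U_P^{-1}U_{PQ}U_Q^{-1}U_{QP}\right)\\
&=\det\left(I+\iint M^{-1}R_\eta\phi\;T(\eta)\,F'(\eta,\nu)\,\nu^2T(\nu)\;
\phi^\top R_\nu\,\rd\eta\,\rd\nu\right).
\end{align*}
Expand the determinant as a sum of traces of exterior powers, and apply the
Cauchy--Binet formula twice.
\end{proof}

\begin{proposition}
Fix an integer $\ell\ge1$, and let $\Lambda=(x-\ell r,\,y+\ell r)$. Then
$\mathscr R-\bar{\mathscr R}\to0$ as $r\to\infty$, uniformly over
$\delta\in[0,1]$ and over the sequences $\mathbf s$ for which $x$ and $y$ are
regular.
\label{ratioProposition}
\end{proposition}

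\begin{proof}
Replace every frequency $\eta$ by $\eta/r$. The series in lemma
\ref{ratioLemma} keeps its form, with $T(\eta/r)$ in place of $T$ and
$r^{-2}F(\eta/r,\nu/r)$ in place of $F$. The latter is the kernel of the pair
$Z_\pm(\eta/r)$, which corresponds to $r^2\mathscr J$ and $\sqrt r\,\phi$. We
work with these rescaled functions.

By (\ref{inverseOfB}) and (\ref{regular}), the Hilbert--Schmidt norms of
$B_P^{-1}$ and $B_Q^{-1}$ are at most $C\ell r$. So lemmas
\ref{continuityLemma}, \ref{stringLemma} and \ref{tailLemma} show that
$$
F(\eta,\eta)\,,\;F'(\eta,\eta)\,,\;T(\eta)\;\le\;\frac{C_\ell}{1+\eta^2}\,.
$$
The kernels are positive semi-definite, and so
$$
\left|\det\left[F(\eta_i,\nu_j)\right]\right|
\le\prod_i\sqrt{F(\eta_i,\eta_i)F(\nu_i,\nu_i)}\,,
$$
with the same bound for $F'$. Thus the $n$th integrand is at most
$$
C_\ell^{4n}\prod_{i=1}^n\frac1{(1+\eta_i^2)^2}\,\frac{\nu_i^2}{(1+\nu_i^2)^2}\,.
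$$
This majorant is integrable, the resulting series is summable, and the same
holds for the homogeneous chain.

Take any sequence of chains with $r\to\infty$. By Helly's theorem, applied to
the increasing functions $\eta\bar Z$, we may pass to a subsequence along which
the four rescaled homogeneous Stieltjes functions converge pointwise. We may
also assume that $\delta r$ converges in $[0,\infty]$. By lemma
\ref{stringLemma}, the Stieltjes functions of the modulated chain have the same
limits. By lemma \ref{continuityLemma}, $F-\bar F$ and $F'-\bar F'$ then tend
to zero pointwise. So does $T-\bar T$: this follows from lemma \ref{tailLemma}
if $\delta r$ is bounded, and from $T,\bar T\le\re^{-\delta r}$ otherwise. We
conclude by dominated convergence.
\end{proof}

It remains to remove the boundary.

\begin{lemma}
Let $\Lambda=(x-\ell r,\,y+\ell r)$. For $\delta\in[0,1]$,
$$
\bar m_x^\Lambda\,\bar m_y^\Lambda-\bar m^2\le C\ell^{-1/8}\,\bar g_{xy}\,.
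$$
\label{boundaryLemma}
\end{lemma}

\begin{proof}
Write $\bar m_N(\delta)$ for the magnetisation at the centre of $(-N,N)$.
Consider two homogeneous strings with $N'>N$. The right-hand side of
(\ref{wronskian}) vanishes for $k\le2N$. So their Stieltjes functions differ by
$u'_{2N+1}u_{2N}$, where the prime marks the longer string. By (\ref{kac}),
this is at most $C\min\{1,1/(\eta N)\}$. Apply proposition
\ref{stabilityProposition} and lemma \ref{stringLemma}, and let $N'\to\infty$.
For $\delta>0$, we obtain
\begin{equation}
\ln\frac{\bar m_N(\delta)}{\bar m(\delta)}
\le C\int_0^\infty\frac{\min\{1,\eta/\delta\}}{\sqrt{\eta N}}\,\frac{\rd\eta}\eta
\le\frac C{\sqrt{\delta N}}\,.
\label{finiteSize}
\end{equation}

Take $N=\ell r$ and $\delta_*:=\ell^{-1/2}/r$. By (G), both $\bar m_x^\Lambda$
and $\bar m_y^\Lambda$ are at most $\bar m_N(\delta)$. If $\delta\ge\delta_*$,
then (\ref{finiteSize}) gives
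$$
\bar m_N^2-\bar m^2\le C\ell^{-1/4}\,\bar m^2\le C\ell^{-1/4}\,\bar g_{xy}\,.
$$
If $\delta<\delta_*$, then (G), (\ref{finiteSize}) and (\ref{pfeuty}) give
$$
\bar m_N(\delta)^2\le\bar m_N(\delta_*)^2\le C\delta_*^{1/4}
=C\ell^{-1/8}r^{-1/4}\le C\ell^{-1/8}\,\bar g_{xy}\,.\qedhere
$$
\end{proof}

\begin{proof}[Proof of the third statement of theorem \ref{mainTheorem}]
Fix $\ell$, and let $\Lambda$ be as in the lemma. By (G) and (GHS),
\begin{equation}
0\le g_{xy}^\Lambda-g_{xy}\le m_x^\Lambda m_y^\Lambda-m_xm_y\,.
\label{sandwich}
\end{equation}
For the homogeneous chain, this inequality and lemma \ref{boundaryLemma} yield
$$
\bar g_{xy}\le\bar g_{xy}^\Lambda\le\left(1+C\ell^{-1/8}\right)\bar g_{xy}\,.
$$
Now let $\delta\to0$ and $r\to\infty$. Since $\bar{\mathscr R}\ge1$,
propositions \ref{amplitudeProposition} and \ref{ratioProposition} show that
$$
g_{xy}^\Lambda=\big(A_xA_y+o(1)\big)\,\bar g_{xy}^\Lambda\,.
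$$
By proposition \ref{amplitudeProposition} again, the right-hand side of
(\ref{sandwich}) equals
$$
A_xA_y\left(\bar m_x^\Lambda\bar m_y^\Lambda-\bar m^2\right)
+o\left(\bar m_x^\Lambda\bar m_y^\Lambda\right)
\le\big(C\ell^{-1/8}+o(1)\big)\,\bar g_{xy}\,.
$$
Hence $\limsup\,|g_{xy}/\bar g_{xy}-A_xA_y|\le C\ell^{-1/8}$. Finally, let
$\ell\to\infty$.
\end{proof}

\section{Substitution sequences}
\label{substitutionSection}
Constants may now depend on $\zeta$, $J$ and $h$. Put
$\xi(a):=\ln(J(a)/h(a))$, and extend $\xi$ additively to words. The couplings
(\ref{substitutionCouplings}) correspond to
\begin{equation}
s_{2i}=\re^{-2V_i}\,,\qquad s_{2i+1}=\re^{2V_i}/h(\omega_i)^2\,.
\label{substitutionString}
\end{equation}

Let $\rho>1$ be the Perron eigenvalue of the incidence matrix of $\zeta$. We
use the following standard facts (Queff\'elec 2010, Chapter 5; Adamczewski 2004):
\begin{enumerate}
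\item[(S1)] The length of $\zeta^n(a)$ is comparable to $\rho^n$.
\item[(S2)] For some $\kappa_0\in(0,1)$, the letter $a$ occurs
$f_aN+O(N^{1-\kappa_0})$ times in every admissible word of length $N$.
\item[(S3)] A given admissible word occurs in $\zeta^k(b)$ for every letter
$b$, provided that $k$ is large enough.
\item[(S4)] For each $n\ge0$, the word $\omega$ can be cut into {\em tiles of
level $n$}, each of which carries a word $\zeta^n(a)$. We call $a$ the
{\em type} of the tile. Consecutive types spell admissible words, and a tile of
level $n+1$ and type $b$ is the union of tiles of level $n$ whose types spell
$\zeta(b)$.
\end{enumerate}
The {\em height} of a tile is the value of $V$ at its first site. A
{\em return word} is a word $u$ such that its first letter $a$ occurs in it
only once and $ua$ is admissible. By (S2), there are finitely many. The heights
of two successive tiles of level $n$ and the same type differ by
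$\xi(\zeta^n(u))$ for some return word $u$.

Let $d$ be the size of the alphabet. By the Cayley--Hamilton theorem,
$n\mapsto\xi(\zeta^n(u))$ satisfies a linear recurrence of order $d$. Consider
the Jordan form of its companion matrix. Either the sequence decays
exponentially, or the vector formed by $d$ consecutive terms stays away from
zero. We treat the two cases in turn.

\begin{lemma}
Suppose that $|\xi(\zeta^n(u))|\le C\gamma^n$, with $\gamma<1$, for every
return word $u$. Then $V$ is bounded. Moreover, for each positive function
$\psi$ on the alphabet and each sign, there are $y_\infty>0$ and $\kappa>0$
such that, for every interval $I$,
$$
\sum_{i\in I}\re^{\pm2V_i}\,\psi(\omega_i)=y_\infty|I|+O\left(|I|^{1-\kappa}\right).
$$
\label{boundedLemma}
\end{lemma}

\begin{proof}
We claim that the heights of any two tiles $I_1$ and $I_2$ of level $n$ and
type $a$ differ by $O(\gamma^n)$. By hypothesis, this is so when they are a
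bounded number of tiles apart. In general, fix $k\ge1$ such that every
$\zeta^k(b)$ contains all the letters, and let $I_j^*$ be a tile of level $n+k$
and type $a$ that is nearest to $I_j$. The first tile of level $n$ and type $a$
inside $I_j^*$ is a bounded number of tiles away from $I_j$. Its height differs
from that of $I_j^*$ by an amount that depends only on $n$ and $a$. Hence the
difference between the heights of $I_1$ and $I_2$ equals that between the
heights of $I_1^*$ and $I_2^*$, up to $O(\gamma^n)$.

Iterate this step. Each step moves a tile by a bounded multiple of its new
length, so the two tiles are eventually a bounded number of tiles apart. The
claim follows on summing a geometric series. The case $n=0$ shows that $V$ is
bounded.

By the claim, the sum over a tile of level $n$ and type $a$ is
$Y_{n,a}(1+O(\gamma^n))$, where $Y_{n,a}\asymp\rho^n$ does not depend on the
tile. An interval with $|I|\ge\rho^{2n}$ consists of at least $c\rho^n$
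complete tiles, when $n$ is large, and of two incomplete ones. Apply (S2) to
the types of the complete tiles. The mean over $I$ is then
$$
y_n+O\left(\gamma^n+\rho^{-n\kappa_0}\right),\qquad
y_n:=\frac{\sum_af_aY_{n,a}}{\sum_af_a|\zeta^n(a)|}\,.
$$
Taking $I$ very long, we see that $y_n$ converges at the same rate to a limit
$y_\infty>0$. To finish, choose the largest $n$ such that $\rho^{2n}\le|I|$.
\end{proof}

\begin{lemma}
If the hypothesis of lemma \ref{boundedLemma} fails, then there is $z>1$ such
that $\varepsilon_\Lambda\le C|\Lambda|^{-z}$ at $\delta=0$.
\label{unboundedLemma}
\end{lemma}

\begin{proof}
For a finite set of sites $I$, let
$$
\Theta(I):=\Big(\sum_{i\in I}s_{2i}\,\sum_{i\in I}s_{2i+1}\Big)^{1/2}.
$$
By the Cauchy--Schwarz inequality, $\Theta$ is superadditive on disjoint sets.
By (\ref{substitutionString}), its value on a tile depends only on the level
and the type. So the minimum $\Theta_n$ of $\Theta(I)/|I|$ over the tiles of
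level $n$ is non-decreasing in $n$.

There are a return word $u$, with first letter $a$, and a number $c>0$ such
that $|\xi(\zeta^n(u))|\ge c$ for at least one among any $d$ consecutive values
of $n$. Take such an $n$, and fix $k$ such that every $\zeta^k(b)$ contains
$ua$. Each tile of level $n+k$ then contains two tiles $I$ and $I'$ of level
$n$ and type $a$ whose heights differ by $\xi(\zeta^n(u))$. For these,
$$
\Theta(I\cup I')=\cosh\big(\xi(\zeta^n(u))\big)\,\big(\Theta(I)+\Theta(I')\big)\,.
$$
They occupy a fraction of the large tile that is bounded below. Therefore
$\Theta_{n+k}\ge(1+c')\,\Theta_n$, with $c'>0$ independent of $n$. It follows
that $\Theta_n\ge\rho^{n(z-1)}/C$ for some $z>1$.

Now fix any level $n$. Among the return words that begin with $a$, at least
one, say $u'$, satisfies $\xi(\zeta^n(u'))\le0$. Otherwise $V$ would grow
linearly, contrary to (\ref{substitutionCouplings}). By (S3), every interval
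$\Lambda$ with $|\Lambda|\ge C\rho^n$ thus contains two tiles $I<I'$ of level
$n$ and type $a$ such that $I'$ is not higher than $I$. By (\ref{inverseOfB}),
the block of $B^{-1}$ with columns $j\in I$ and rows $i$ such that $i+1\in I'$
has rank one. Computing its norm, we obtain
$$
\varepsilon_\Lambda^{-2}\ge\sum_{j\in I}s_{2j+1}\sum_{i\in I'}s_{2i}
\ge\Theta(I)^2\ge\rho^{2nz}/C\,.
$$
Choose $n$ as large as $|\Lambda|$ allows.
\end{proof}

\begin{proof}[Proof of theorem \ref{luckTheorem}]
If $V$ is bounded, then the $s_k$ are bounded above and below, and
(\ref{inverseOfB}) gives $\varepsilon_\Lambda\asymp|\Lambda|^{-1}$. By lemma
\ref{unboundedLemma}, the hypothesis of lemma \ref{boundedLemma} must then
hold. After division of the odd and the even $s_k$ by their respective means,
that lemma yields (\ref{regular}) at every site. If $V$ is unbounded, then the
hypothesis of lemma \ref{boundedLemma} fails, and lemma \ref{unboundedLemma}
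applies.
\end{proof}

\section{Some illustrations}
\label{illustrationSection}
Say that $\zeta$ is of {\em Pisot type} if all the eigenvalues of its incidence
matrix, apart from $\rho$, lie in the open unit disc. The criticality condition
then removes the only term of $\xi(\zeta^n(a))$ that does not decay. So the
first case of theorem \ref{luckTheorem} occurs for {\em every} choice of
critical couplings. This covers the Fibonacci substitution $a\mapsto ab$,
$b\mapsto a$ and the Thue--Morse substitution $a\mapsto ab$, $b\mapsto ba$.

Next, let $J_i=J(\varphi+i\alpha)$ and $h_i=\re^{-\delta}h(\varphi+i\alpha)$.
Here $J$ and $h$ are smooth positive functions on a torus, $\ln(J/h)$ has mean
zero, and $\alpha$ is Diophantine. Solving the cohomological equation by
Fourier series shows that $V$ is smooth and quasi-periodic. Hence so are the
two sequences in (\ref{substitutionString}). Solving the equation once more
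shows that their centred sums are bounded. Thus all the sites are regular,
whatever the amplitude of the modulation.

Thirdly, let the $s_k$ be independent with a common gamma distribution, as in
Marklof {\em et al.} (2007). More generally, let the odd and the even terms
have one law each, with $\mathbb E\,s^{1+\epsilon}<\infty$ for some
$\epsilon>0$ and $\mathbb E\,|\ln s|<\infty$. By the Marcinkiewicz--Zygmund law
and the Borel--Cantelli lemma, each site is almost surely regular after
normalisation, with a random $D$ whose law does not depend on the site. So
$m_x\sim A_x(2\delta)^{1/8}$ almost surely, and the third statement of theorem
\ref{mainTheorem} holds in probability. The choice $s_{2i}\equiv1$ gives
$h_i=\re^{-\delta}J_i$. This is the locally correlated disorder for which
Hoyos, Laflorencie, Vieira \& Vojta (2011) predicted that the homogeneous
critical point is stable when the disorder is not too broad.

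Finally, consider the classical Ising model at inverse temperature $\beta$ on
the zig-zag half-plane, with plus boundary conditions. Let $E_k>0$ be the
coupling between the columns $k-1$ and $k$, and define $\theta_k\in(0,\pi/2)$
by $\tan(\theta_k/2)=\re^{-2\beta E_k}$. Let $B$ be the semi-infinite
bidiagonal matrix with
$$
J_k=\cos\theta_{2k-1}\cos\theta_{2k}\,,\qquad
h_{k+1}=\sin\theta_{2k}\sin\theta_{2k+1}\,,\qquad k\ge1\,,
$$
and let $U$ be the partial isometry in its polar decomposition. Theorem 1.1 of
Chelkak {\em et al.} (2019) states that the magnetisation in the column $2n$
is $\mathscr M_n=|\det U_{[1,n]}|$.

\begin{corollary}
Suppose that the pair $(E_{2k-1},E_{2k})$ is a function of $\omega_k$, and that
$\zeta$ is of Pisot type. Let $\delta(\beta)$ be the mean of
$\ln(\sinh2\beta E_{2k-1}\,\sinh2\beta E_{2k})$ over $k$, and let $\beta_c$ be
its zero. Then, for $\beta\ge\beta_c$ close to $\beta_c$,
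$$
C^{-1}(\beta-\beta_c)^{1/8}\le\liminf_{n\to\infty}\mathscr M_n
\le\limsup_{n\to\infty}\mathscr M_n\le C\,(\beta-\beta_c)^{1/8}\,.
$$
\end{corollary}

\begin{proof}
Since $B$ is bounded, (\ref{polarIntegral}) and lemma \ref{determinantLemma}
remain valid, with $Z_+$ given by the infinite continued fraction. As
$\tilde R_\eta\le R_\eta$, dominated convergence gives
$\mathscr M_n=m_{n+1}^{(1,\infty)}$.

Let $V_{k+1}-V_k=\ln(\cot\theta_{2k-1}\cot\theta_{2k})-\delta(\beta)$, and
recall that $\cot\theta_k=\sinh2\beta E_k$. Then (\ref{couplings}) holds with
$\delta=\delta(\beta)$ and
$$
s_{2k+1}=\frac{\re^{2V_k}}{\sin^2\theta_{2k-1}}\,,\qquad
s_{2k+2}=\re^{-2V_k}\,\frac{\tan^2\theta_{2k-1}}{\cos^2\theta_{2k}}\,.
$$
The increments of $V$ are a function of the letter with mean zero. As $\zeta$
is of Pisot type, lemma \ref{boundedLemma} applies, with constants that are
uniform for $\beta$ near $\beta_c$. Now use the first statement of theorem
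\ref{mainTheorem}, equation (\ref{pfeuty}), and the fact that
$\delta'(\beta_c)>0$.
\end{proof}

\appendix

\section{Proof of lemma \ref{fermionLemma}}
\label{fermionAppendix}
The bond variables $\hat\sigma_i:=\sigma_i\sigma_{i+1}$, for $p\le i<q$, are
subject only to the constraint $\prod_i\hat\sigma_i=1$. If $\hat X_i$ flips
$\hat\sigma_i$, then $X_i=\hat X_{i-1}\hat X_i$. Lift the constraint, and
introduce the anticommuting self-adjoint operators
$$
\alpha_i:=\hat X_i\prod_{l<i}\hat\sigma_l\,,\qquad
\beta_i:=\ri\,\alpha_i\hat\sigma_i\,.
$$
Then $\hat\sigma_i=-\ri\,\alpha_i\beta_i$ and
$\hat X_{i-1}\hat X_i=\ri\,\alpha_i\beta_{i-1}$, so that
$$
H=\ri\sum_{i,j}B_{ij}\,\alpha_i\beta_j\,.
$$
The singular value decomposition of the invertible matrix $B$ splits $H$ into
independent modes. The ground state is therefore unique and Gaussian, with
$$
\langle-\ri\,\alpha_i\beta_j\rangle=U_{ij}\,,\qquad
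\langle\alpha_i\alpha_j\rangle=\langle\beta_i\beta_j\rangle=\delta_{ij}\,.
$$
By Wick's theorem, $\langle\prod_{i\in S}\hat\sigma_i\rangle=\det U_S$ for
every set $S$. Since $\det B>0$, we have $\det U=1$, and so this state
satisfies the constraint. The lemma follows from
$\sigma_x=\prod_{i<x}\hat\sigma_i=\prod_{i\ge x}\hat\sigma_i$.

We also obtain $g_{xy}^\Lambda=\det U_{[x,y)}$. For the homogeneous chain, the
doubly infinite matrix $B$ and its adjoint are injective, so $U$ converges
strongly to the polar factor of that matrix as $\Lambda\to\mathbb Z$. Hence
$\bar g_{xy}$ is the Toeplitz determinant evaluated by Pfeuty (1970). Finally,
(G) gives
$$
\bar m^2\le\bar g_{xy}\le\bar m_{\lfloor|x-y|/2\rfloor}^2\,,
$$
in the notation of lemma \ref{boundaryLemma}. Thus $\bar m^2$ is the limit of
$\bar g_{xy}$ as $|x-y|\to\infty$, which is the quantity computed there.

\end{document}
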